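\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\GL{\mathrm{GL}}
\def\Sym{\mathrm{Sym}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}

\title{Partial spines of the space of lattices and the Minkowski--Hlawka theorem in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The well-rounded retraction deforms every continuous family of unimodular lattices in $\R^n$
to a family with minimal norm at least $1$. By the Minkowski--Hlawka theorem, a single lattice
can be deformed to have minimal norm of order $n$. In this paper, we determine what happens
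between these two extremes. If $k\sim\alpha\binom n2$, then the largest minimal norm that can be
reached in all $k$-dimensional families is $n^{\sqrt{1-\alpha}+o(1)}$. For all $n$ and $k$, our upper and lower
bounds differ by a factor $O(\log^3 n)$. The deformations go into
intrinsically defined, highly connected $\GL(n,\Z)$-stable subspaces, which we call partial spines.
We also show that every family of dimension $o(n^2/\log n)$ can be deformed so that all of its
members have the Minkowski--Hlawka packing density $2^{-n-o(n)}$ or more.
The main step is an estimate of the Morse index of critical points of theta functions.
\end{abstract}

\section{Introduction}

Let $n\geq 2$, and let $X_n=\mathrm{SL}(n,\R)/\mathrm{SO}(n)$ be the space of marked unimodular
lattices in $\R^n$ up to isometry, or equivalently of positive definite quadratic forms of
determinant $1$. It is contractible, and $\GL(n,\Z)$ acts properly on it by changing the marking.
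For a lattice $\Lambda$, let
$$m(\Lambda)=\min\{|v|^2\mid v\in\Lambda-\{0\}\}$$
be its minimal norm. For $a>0$, the {\em thick part}
$$X_n(a)=\{\Lambda\in X_n\mid m(\Lambda)\geq a\}$$
is stable under $\GL(n,\Z)$, and its quotient is compact by Mahler's criterion.

There are two classical ways to make $m$ large. The first one is the well-rounded deformation
retraction of Soul\'e, Lannes and Ash \cite{as2}. It moves all lattices at once, continuously and
equivariantly, into a spine contained in $X_n(1)$. This spine has dimension $\binom n2$, the virtual
cohomological dimension of $\GL(n,\Z)$ \cite{bs}, and it contains no smaller spine \cite{ps}.
But a well-rounded lattice can be a very poor sphere packing, as $\Z^n$ shows.

The second one is the Minkowski--Hlawka theorem \cite{hl}. It gives a lattice of packing density at
least $2^{-n}$, so that the Hermite constant $\gamma_n=\max_{X_n} m$ satisfies
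$$(1+o(1))\frac{n}{2\pi e}\leq \gamma_n\leq n,$$
the upper bound being Minkowski's. See \cite{kl} for an improvement of the density by a factor of order $n^2$.
The proof is by averaging, and it gives no way to move lattices continuously.

In \cite{ji}, Ji took the well-rounded retraction as the model for constructing spines of the
Teichm\"uller space $\T_g$. He showed that the $\varepsilon$-thick part is an intrinsic
deformation retract for small $\varepsilon$, asked how much further such deformations can be pushed,
and suggested that good spines should consist of surfaces that are rounded in a strong sense. For the
dimension of spines of $\T_g$, see \cite{am} and the preprint \cite{ir}.
The problem of {\em how rounded} one can get is already unsolved in the model case of lattices,
and it is this case that we treat.

Every spine of $X_n$ contains $\Z^n$, so the whole space cannot be pushed beyond $X_n(1)$. The natural problem is
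therefore to find how much of the topology of the quotient can be pushed into $X_n(a)$ for
large $a$. Let $w_k(n)$ be the supremum of those $a$ such that every family of lattices over a finite
complex of dimension at most $k$, with arbitrary monodromy in $\GL(n,\Z)$, can be deformed into $X_n(a)$.
(See \S 2 for precise definitions.) Then $w_0(n)=\gamma_n$, and $w_k(n)=1$ for $k\geq\binom n2$.

In this paper, we determine $w_k(n)$ for all $k$ up to a logarithmic factor. Let $d=d(n,k)$ be the least
positive integer such that
\begin{equation}\label{def-d}
\binom n2-\binom d2\leq k.
\end{equation}
Theorem \ref{main} says that, for an absolute constant $c>0$,
\begin{equation}\label{law}
c\Big(\frac{d}{\log^3 n}\Big)^{d/n}\ \leq\ w_k(n)\ \leq\ \gamma_d^{\,d/n}\ \leq\ d^{\,d/n}.
\end{equation}
In particular,
$$\frac{\log w_k(n)}{\log n}\to\sqrt{1-\alpha}\qquad\text{when } n\to\infty \text{ and }
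k\Big/\binom n2\to\alpha\in[0,1].$$
The upper bound comes from a family which is forced to contain an orthogonal sum of a lattice of rank
$d$ and $n-d$ lattices of rank one. The lower bound says that this is essentially the only obstruction.
Thus the well-rounded retraction can be improved by a power of $n$ on every family whose dimension is at most a fixed
fraction, less than one, of the virtual cohomological dimension. It also follows that the homology of
torsion-free subgroups of $\GL(n,\Z)$ in these degrees is carried by such lattices, and that the thick
parts are highly connected up to a logarithmic change of $a$ (Corollary \ref{homology}).

The second result removes the logarithmic loss when $k$ is somewhat smaller. Theorem \ref{mh} says that if
$n\geq 20$ and $k\leq n^2/(100\log n)$, then every $k$-dimensional family can be deformed so that
{\em all} of its members have packing density at least
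$$\frac{2^{-n}}{200\,n^3}\,e^{-8\sqrt{k\log n}}.$$
Hence the Minkowski--Hlawka bound $(1+o(1))n/2\pi e$ holds for $w_k(n)$ whenever $k=o(n^2/\log n)$.
The order $n^2/\log n$ is the correct threshold (Remark \ref{threshold}).

The proofs use Morse theory. Ash \cite{as1} showed that $m$ is a topological Morse function, but it is of
no direct use here, because it has local maxima of bounded height, such as the root lattice $A_n$. We use
theta functions instead. The key point, Proposition \ref{index}, is that a critical point of a theta function whose
value is not already small has either a large Morse index or a dense sublattice of large rank.
Its proof depends on the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{rs}.

Hessians of theta functions and Epstein zeta functions have been studied at special lattices, for example in
\cite{ss} and \cite{hm}. The closest precedent for our index estimates is \cite{ers}, where
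the trace of the Hessian of an Epstein zeta function is used to exclude local maxima.
We know of no earlier estimates of $w_k(n)$ in the intermediate range.

We prove no positive result for $\T_g$. In fact, the direct analogue of (\ref{law}) for $\T_g$ is false,
as explained in Remark \ref{teich}.

\section{Definition of partial spines and examples}

A {\em family of dimension at most $k$} is a nonempty finite CW-complex $B$ with $\dim B\leq k$, together with
a local system of free abelian groups of rank $n$ on $B$. A {\em metric} on the family is a continuous choice of
inner products of determinant $1$ on the fibers, i.e., a section of the associated flat bundle with fiber
$X_n$. Since $X_n$ is contractible, metrics exist and any two of them are homotopic. If $U\subset X_n$ is
stable under $\GL(n,\Z)$, it makes sense to say that a metric takes values in $U$. The {\em $k$-th width} is
$$w_k(n)=\sup\{a\mid \text{every family of dimension}\leq k\text{ has a metric with values in }X_n(a)\}.$$

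Recall that a pair $(U',U)$ is {\em $k$-connected} if for $0\leq j\leq k$, every map
$(D^j,\partial D^j)\to(U',U)$ is homotopic relative to $\partial D^j$ to a map into $U$.
A subset $S$ of $X_n$ is called a {\em $k$-spine}, or a {\em partial spine}, if
\begin{enumerate}
\item $S$ is stable under $\GL(n,\Z)$,
\item and $(X_n,S)$ is $k$-connected, i.e., $S$ is nonempty and $(k-1)$-connected.
\end{enumerate}
An equivariant deformation retract of $X_n$ is a $k$-spine for every $k$.

\begin{prop}\label{compress}
Let $U\subset U'$ be $\GL(n,\Z)$-stable subsets of $X_n$ such that $(U',U)$ is $k$-connected.
On a family of dimension at most $k$, every metric with values in $U'$ is homotopic to a metric with values in $U$.
In particular, if $X_n(a)$ contains a $k$-spine, then $w_k(n)\geq a$.
\end{prop}
\begin{proof}
Suppose that the metric takes values in $U$ over the $(j-1)$-skeleton. The local system is trivial
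when pulled back to a closed $j$-cell, so the metric gives a map $(D^j,\partial D^j)\to(U',U)$.
Compress this map into $U$ for each $j$-cell, and extend the resulting homotopy over $B$ through sections of the bundle with
fiber $U'$. The result follows by induction on $j$.
\end{proof}

\begin{exam}\label{wr}
A lattice is {\em well-rounded} if its minimal vectors span $\R^n$. The set $W_n\subset X_n$ of such
lattices is a $\GL(n,\Z)$-equivariant deformation retract of $X_n$, and $m$ does not decrease during the retraction
(see \cite{as2} and the summary in \cite[\S 3]{ji}). For $\Lambda\in W_n$, any $n$ independent
minimal vectors generate a sublattice of determinant at least $1$. Hadamard's inequality then gives
$m(\Lambda)\geq 1$, with equality only if $\Lambda\cong\Z^n$.
Hence $X_n(a)$ is contractible for $a\leq 1$, and $w_k(n)\geq 1$ for all $k$.
\end{exam}

The next family gives the upper bound for the widths. The underlying duality between unipotent cycles
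and Levi subgroups is well known, see \cite{ab}.

\begin{prop}\label{upper}
Let $1\leq d\leq n$. There is a family over a closed manifold of dimension $\binom n2-\binom d2$
such that, for every metric, some fiber has minimal norm at most $\gamma_d^{\,d/n}$.
\end{prop}
\begin{proof}
Consider the partition $n=d+1+\cdots+1$. Let $N$ be the group of real block upper triangular matrices
with identity diagonal blocks, and $N_\Z$ its subgroup of integral matrices.
Then $B=N/N_\Z$ is a closed manifold of dimension $\binom n2-\binom d2$, and the inclusion
$N_\Z\subset\GL(n,\Z)$ defines a family over it. A metric is a continuous map $Q$ from $N$ to the positive
definite matrices of determinant $1$ such that $Q(xg)=g^TQ(x)g$ for $g\in N_\Z$.

There is a unique, continuous decomposition $Q(x)=\psi(x)^TD(x)\psi(x)$ with $\psi(x)\in N$ and $D(x)$ block
diagonal. By uniqueness, $\psi(xg)=\psi(x)g$. Since $N$ is an affine space of matrices, the straight line homotopy from
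$\psi$ to the identity is equivariant. So $\psi$ induces a map $B\to B$ homotopic to the identity, which must be
surjective. Therefore $\psi(x)=I$ for some $x$, and then
$Q(x)=\mathrm{diag}(D_0,a_{d+1},\dots,a_n)$. The minimal norm $m$ of this form satisfies
$m^d\leq\gamma_d^{\,d}\det D_0$ and $m\leq a_i$ for all $i$. Multiplying these inequalities gives $m^n\leq\gamma_d^{\,d}$.
\end{proof}

\begin{rem}
The same proof works for any subgroup of finite index in $N_\Z$, so the obstruction is not caused by torsion.
Taking $d=1$ shows that $w_k(n)=1$ for $k\geq\binom n2$.
\end{rem}

To construct partial spines, we use the following standard consequence of Morse theory. Call
$F:X_n\to\R$ an {\em exhaustion} if it is smooth and $\GL(n,\Z)$-invariant, and each set $\{F\leq b\}$ has compact
quotient. The {\em index} of a possibly degenerate critical point is the number of negative eigenvalues
of the Hessian. The critical points of index at most $k$ form a closed set.

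\begin{prop}\label{morse}
Let $F$ be an exhaustion, and $b_0<b_1\leq\infty$. Suppose that every critical point with
$b_0\leq F\leq b_1$ has index greater than $k$. Then the pair $(\{F<b_1\},\{F<b_0\})$ is $k$-connected.
\end{prop}
\begin{proof}
Since homotopies lift to coverings, we may work on the manifold $\Gamma\backslash X_n$, where $\Gamma$ is a
torsion-free subgroup of finite index. There $F$ is proper and bounded below, so its values at critical points of index at most $k$
form a closed set $Z\subset\R$.

Consider a map of $(D^j,\partial D^j)$ to the pair, where $j\leq k$. Choose $b_0'<b_0<b_1'<b_1$ such that $F<b_0'$ on the image
of $\partial D^j$, $F<b_1'$ on the image of $D^j$, and $Z\cap[b_0',b_1']=\emptyset$.
Approximate $F$ in the strong $C^2$ topology by a Morse function $F'$ having $b_0',b_1'$ as regular values.
If the approximation is close enough, then $\{F'\leq b_i'\}\subset\{F<b_i\}$ for $i=0,1$, the given map goes into the pair
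$(\{F'\leq b_1'\},\{F'\leq b_0'\})$, and by compactness all critical points of $F'$ with values in $[b_0',b_1']$
have index greater than $k$. Up to homotopy, the larger sublevel set of $F'$ is obtained from the smaller one by attaching cells of
dimension greater than $k$ \cite[\S 3]{mi}. Hence the map can be compressed.
\end{proof}

\begin{exam}\label{radial}
Up to constants, our exhaustions will have the form $F(\Lambda)=\sum_{v\neq0}f(|v|^2)$. Here $f>0$, $f'<0$, $f''>0$,
the function $f$ and its derivatives decay exponentially at infinity, and the sum is over $\Lambda-\{0\}$.

Let $\Sym$ be the space of symmetric $n\times n$ matrices with the inner product $\tr(HH')$, and $\Sym_0$ the subspace of trace
zero. Then $H\mapsto e^{H/2}\Lambda$, $H\in\Sym_0$, is a chart of $X_n$ at $\Lambda$, and in this chart
$F=\sum f(\langle e^Hv,v\rangle)$. Differentiating once, we see that $\Lambda$ is critical if and only if
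\begin{equation}\label{critical}
-\sum_{v\neq0}f'(|v|^2)\,vv^T=\sigma I\quad\text{for some }\sigma>0.
\end{equation}
Differentiating again, we see that the Hessian at a critical point is
\begin{equation}\label{hessian}
P(H)-\sigma\tr(H^2),\qquad\text{where}\quad P(H)=\sum_{v\neq0}f''(|v|^2)\langle Hv,v\rangle^2 .
\end{equation}
The form $P$ is positive semidefinite on $\Sym$. Its restriction to a subspace $E$ has trace
$\sum f''(|v|^2)\,\|\mathrm{pr}_E(vv^T)\|^2$, where $\mathrm{pr}_E$ is the orthogonal projection.
So an upper bound on this trace gives a lower bound on the index.
\end{exam}

\section{Deformation of families to the thick part and critical points of theta functions}

For a Euclidean lattice $L$ of any rank and determinant (i.e., covolume), and $t>0$, put
$$\theta_t(L)=\sum_{v\in L-\{0\}}e^{-\pi t|v|^2}.$$
Summing over the multiples of a minimal vector shows that $\theta_t\to\infty$ as $m\to0$.
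Hence $\theta_t$ is an exhaustion of $X_n$. We first collect some elementary facts; compare \cite{ba}.

\begin{lem}\label{gauss}
Let $L$ be a lattice of rank $p$ spanning a Euclidean space $V$, and $L^*$ its dual.
\begin{enumerate}
\item $t^{p/2}(1+\theta_t(L))=(\det L)^{-1}(1+\theta_{1/t}(L^*))$, and this is nondecreasing in $t$.
\item For $z\in V$, we have $\sum_{v\in z+L}e^{-\pi t|v|^2}\leq 1+\theta_t(L)$.
\item If $p=n$ and $t\,m(L)\geq n$, then $\theta_t(L)\leq e^{-t\,m(L)}$.
\item $\sum_{v\in L}\pi|v|^2e^{-\pi|v|^2}\geq\theta_1(L)/25$.
\end{enumerate}
\end{lem}
\begin{proof}
Statements (1) and (2) follow from the Poisson summation formula, since the Fourier transform of a Gaussian is a positive Gaussian.

For (3), write $m=m(L)$. Comparing volumes shows that for $j\geq1$ at most $(2j+3)^n\leq5^{nj}$ vectors satisfy
$j\leq|v|/\sqrt m<j+1$. Since $tm\geq n\geq2$ and $\pi-\log5>3/2$,
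$$\theta_t(L)\leq\sum_{j\geq1}(5^ne^{-\pi tm})^j\leq\sum_{j\geq1}e^{-3tmj/2}\leq e^{-tm}.$$

For (4), it suffices to treat each line through the origin separately, i.e., to show that
$\sum_{j\geq1}xj^2e^{-xj^2}\geq\frac1{25}\sum_{j\geq1}e^{-xj^2}$ for $x>0$. This is clear if $x\geq1/4$.
If $x<1/4$, at least $1/(2\sqrt x)$ positive integers $j$ satisfy $1\leq xj^2\leq4$, and each contributes at least $4e^{-4}$
to the left side. On the other hand, $\sum_{j\geq1}e^{-xj^2}\leq\sqrt\pi/(2\sqrt x)$, and $4e^{-4}/\sqrt\pi>1/25$.
\end{proof}

The one deep result that we need is the reverse Minkowski theorem.

\begin{thm}[Regev and Stephens-Davidowitz \cite{rs}]\label{reverse}
Let $M$ be a lattice of rank $p\geq1$ all of whose sublattices have determinant at least $1$.
Then $1+\theta_t(M)\leq3/2$ for $t\geq100(\log p+2)^2$.
\end{thm}

Fix an absolute constant $C_0$ such that $K=C_0\log n$ satisfies $K^2\geq200(\log n+2)^2$ for all $n\geq2$.
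By scaling, if $M$ has rank at most $n$ and $\det M'\geq K^{\rk M'}$ for every sublattice $M'$ of $M$, then
\begin{equation}\label{rm}
\sum_{w\in M}e^{-\pi|w|^2/2}\leq\frac32.
\end{equation}

The following is the main estimate of this paper.

\begin{prop}\label{index}
Let $r\geq\log(2000n^2)$, and let $\Lambda\in X_n$ be a critical point of $\theta_t$ with $\theta_t(\Lambda)\geq e^{-r}$.
Then there is an integer $p$ with $0\leq p\leq n$ such that
\begin{equation}\label{det-bound}
t^n\leq K^{2p}(3r)^{n-p}
\end{equation}
and the index of $\Lambda$ is at least
\begin{equation}\label{index-bound}
\binom n2-\binom p2-17rn.
\end{equation}
\end{prop}
\begin{proof}
Put $L=\sqrt t\,\Lambda$, so that $(\det L)^2=t^n$, and write $\theta=\theta_1(L)=\theta_t(\Lambda)$.
We use (\ref{critical}) and (\ref{hessian}) for $L$ and $f(q)=e^{-\pi q}$. Thus
\begin{equation}\label{isotropy}
\sum_{v\in L}\pi e^{-\pi|v|^2}vv^T=\sigma I .
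\end{equation}
Taking the trace and using Lemma \ref{gauss}(4) gives $n\sigma\geq\theta/25$. Since $\theta\geq e^{-r}$,
\begin{equation}\label{mass}
1+\theta\leq2e^r\theta\leq50\,n\,e^r\sigma .
\end{equation}

\vspace{.05in}
{\em Step} (1): {\em the dense sublattice.}
Choose a sublattice $L_0$ of $L$ which minimizes $\det(L_0)/K^{\rk L_0}$, where the zero sublattice is allowed and has
determinant $1$. The minimum exists because only finitely many sublattices have determinant at most $K^n$.
(This is the construction behind the canonical filtration of Stuhler and Grayson \cite{gr}.)
Let $p=\rk L_0$ and let $V$ be the span of $L_0$. By minimality, $L_0=L\cap V$ and
\begin{equation}\label{det-L0}
\det L_0\leq K^p.
\end{equation}
Let $M$ be the orthogonal projection of $L$ to $V^\perp$. A sublattice $M'$ of $M$ has a preimage $L'\supset L_0$ in $L$, and
$\det M'=\det L'/\det L_0\geq K^{\rk M'}$, again by minimality. So (\ref{rm}) holds for $M$.

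For $v\in L$, write $v=u+w$ with $u\in V$ and $w\in M$, and put
$$x=\pi|u|^2,\qquad y=\pi|w|^2 .$$

\vspace{.05in}
{\em Step} (2): {\em vectors far from $V$ are negligible.} We claim that
\begin{equation}\label{tail}
T:=\sum_{v\in L,\ y>8r}(y^2+2xy)\,e^{-x-y}\leq\frac\sigma2 .
\end{equation}
When $w$ is fixed, $u$ ranges over a translate of $L_0$ in $V$. By Lemma \ref{gauss}(2), the sum of $e^{-x}$ over this translate is at most
$1+\theta_1(L_0)\leq1+\theta$. Using $x\leq ne^{x/n}$ and Lemma \ref{gauss}(1), (2), the sum of $xe^{-x}$ over it is at most
$$n\big(1+\theta_{1-1/n}(L_0)\big)\leq n(1-1/n)^{-n/2}(1+\theta)\leq2n(1+\theta).$$
Moreover, $y\leq2e^{y/4}$ and $y^2\leq9e^{y/4}$, so $y^2+4ny\leq13ne^{y/4}$. Therefore, by (\ref{rm}) and (\ref{mass}),
\begin{align*}
T&\leq(1+\theta)\sum_{w\in M,\ y>8r}(y^2+4ny)e^{-y}\\
&\leq13n\,e^{-2r}(1+\theta)\sum_{w\in M}e^{-y/2}\leq1000\,n^2e^{-r}\sigma .
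\end{align*}
The assumption on $r$ gives (\ref{tail}).

\vspace{.05in}
{\em Step} (3): {\em the determinant.}
The vectors $w\in M$ with $y\leq8r$ span $V^\perp$. Otherwise, some unit vector $\xi\in V^\perp$ is orthogonal to all of them.
Then (\ref{isotropy}) and (\ref{tail}) give the contradiction
$$\sigma=\sum_{v\in L}\pi\langle w,\xi\rangle^2e^{-x-y}\leq\sum_{v\in L,\ y>8r}y\,e^{-x-y}\leq T\leq\frac\sigma2 .$$
By Hadamard's inequality, $(\det M)^2\leq(8r/\pi)^{n-p}\leq(3r)^{n-p}$. Together with (\ref{det-L0}) and
$\det L=\det L_0\cdot\det M$, this proves (\ref{det-bound}).

\vspace{.05in}
{\em Step} (4): {\em the index.}
Let $E\subset\Sym$ consist of the matrices whose quadratic forms vanish on $V$. Then
$$\dim E=\binom{n+1}2-\binom{p+1}2\geq\binom n2-\binom p2 .$$
The projection of $vv^T$ to $E$ is $vv^T-uu^T$, whose squared norm is $|v|^4-|u|^4$. Hence
$$\tr(P|_E)=\sum_{v\in L}(y^2+2xy)e^{-x-y}\leq16r\sum_{v\in L}(x+y)e^{-x-y}+T\leq\Big(16rn+\frac12\Big)\sigma,$$
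where we have used the trace of (\ref{isotropy}). Since $P$ is positive semidefinite, at most $16rn+\frac12$ eigenvalues of $P|_E$
are greater than or equal to $\sigma$. The form (\ref{hessian}) is negative definite on the sum of the other eigenspaces.
Intersecting this sum with $\Sym_0$ lowers its dimension by at most one, and (\ref{index-bound}) follows.
\end{proof}

We can now prove the first result of this paper.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. Let $n\geq2$, $k\geq0$, and let $d$ be the least positive integer satisfying
(\ref{def-d}). For every $a$ with
$$0<a\leq c\,(d/\log^3n)^{d/n},$$
there is a $k$-spine $S$ such that
$$X_n(\pi a\log^2n)\subset S\subset X_n(a).$$
For $a>\gamma_d^{\,d/n}$, the thick part $X_n(a)$ contains no $k$-spine. Moreover,
$$c\,(d/\log^3n)^{d/n}\leq w_k(n)\leq\gamma_d^{\,d/n}\leq d^{\,d/n}.$$
\end{thm}
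\begin{proof}
By Propositions \ref{compress} and \ref{upper}, we only need to construct $S$. Let $n_0$ be a sufficiently large absolute
constant. We distinguish two cases.

\vspace{.05in}
{\em Case} (1): $n<n_0$ or $d<n/\log n$. Then $(d/\log^3n)^{d/n}$ is bounded by an absolute constant, so $a\leq1$ if $c$ is small enough.
By Example \ref{wr}, and since $\pi\log^2n\geq1$, we can take $S=X_n(a)$.

\vspace{.05in}
{\em Case} (2): $n\geq n_0$ and $d\geq n/\log n$. Put
$$r=\frac d{\log n},\qquad t=\frac r{\pi a},\qquad S=\{\Lambda\in X_n\mid\theta_t(\Lambda)<e^{-r}\},$$
and let $\rho=3r/K^2=3d/(C_0^2\log^3n)$. We have $r\geq n/\log^2n$. So for large $n_0$,
$$d\geq4,\qquad\log(2000n^2)\leq r<n,\qquad1\leq\rho\leq n .$$

If $\Lambda\in S$, then $e^{-\pi t\,m(\Lambda)}<e^{-r}$, i.e., $m(\Lambda)>a$. Conversely, if $m(\Lambda)\geq\pi a\log^2n$, then
$t\,m(\Lambda)\geq r\log^2n\geq n$, and $\Lambda\in S$ by Lemma \ref{gauss}(3). This proves the two inclusions.

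By Proposition \ref{morse}, it remains to show that $\theta_t$ has no critical point of index at most $k$ outside $S$.
Suppose that there is one, and let $p$ be the integer given by Proposition \ref{index}. By the minimality of $d$,
$$\binom n2-\binom p2-17rn\leq k<\binom n2-\binom{d-1}2 .$$
If $p\leq d-1$, this gives
$$(d-1-p)\frac d4\leq\frac{(d-1-p)(d+p-2)}2=\binom{d-1}2-\binom p2<\frac{17dn}{\log n}.$$
So in any case $p\geq d-69n/\log n$. Now (\ref{det-bound}) and $1\leq\rho\leq n$ imply that
$$\frac r{\pi a}=t\leq3r\rho^{-p/n}\leq3e^{69}r\rho^{-d/n}.$$
Since $3/C_0^2\leq1$ and $d\leq n$, we obtain
$$a\geq\frac{\rho^{d/n}}{3\pi e^{69}}\geq\frac1{\pi e^{69}C_0^2}\Big(\frac d{\log^3n}\Big)^{d/n}.$$
This contradicts the assumption on $a$ if $c$ is small enough.
\end{proof}

Note that $S$ is defined only in terms of the lengths of lattice vectors, so it is intrinsic in the sense of \cite{ji}.

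\begin{cor}\label{homology}
Let $0<a\leq c\,(d/\log^3n)^{d/n}$, with $c$ and $d=d(n,k)$ as in Theorem \ref{main}.
\begin{enumerate}
\item For $0\leq j<k$, every map from the $j$-sphere to $X_n(\pi a\log^2n)$ extends to a map from $D^{j+1}$ to $X_n(a)$.
\item For every torsion-free subgroup $\Gamma\subset\GL(n,\Z)$, every $\Gamma$-module $A$, and $j\leq k$, the map
$H_j(\Gamma\backslash X_n(a);A)\to H_j(\Gamma;A)$ is surjective, and the map
$H^j(\Gamma;A)\to H^j(\Gamma\backslash X_n(a);A)$ is injective.
\end{enumerate}
\end{cor}
\begin{proof}
The first statement holds because $S$ is $(k-1)$-connected. The pair $(\Gamma\backslash X_n,\Gamma\backslash S)$ is $k$-connected, so
the second statement holds with $S$ in place of $X_n(a)$. It follows for $X_n(a)$ because $S\subset X_n(a)$.
\end{proof}

In particular, a locally finite cycle of codimension $k$ in $\Gamma\backslash X_n$ which is not homologous to zero must pass through
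a lattice of minimal norm at least $c\,(d/\log^3n)^{d/n}$.

\section{Deformation of families to lattices of Minkowski--Hlawka density}

The factor $\log^3n$ in Theorem \ref{main} is too large a loss for the packing density
$$\Delta(\Lambda)=2^{-n}\,\frac{(\pi\,m(\Lambda))^{n/2}}{(n/2)!},\qquad\text{where }x!=\int_0^\infty t^xe^{-t}\,dt .$$
In this section we avoid it by starting from the well-rounded retract and following a one-parameter family of exhaustions.
Theorem \ref{reverse} is not used.

Until the end of Proposition \ref{param}, fix $n\geq4$, an integer $0\leq k\leq n(n-1)/8$, and a real number $u$ with $1\leq u\leq n/4$. Put
$$s=\frac n2-u,\qquad\kappa=\frac k{n-1},\qquad b=u-2\kappa .$$
Then $s\geq n/4\geq u$ and $b+s=n/2-2\kappa\geq1$. For $\tau>0$, define
$$F_\tau(\Lambda)=\int_\tau^\infty\theta_t(\Lambda)\,t^{s-1}\,dt,\qquad G_\tau=\tau^bF_\tau-3\tau .$$
Thus $F_\tau$ is a truncated Epstein zeta function. It has the form in Example \ref{radial}, with
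$$f(q)=\int_\tau^\infty e^{-\pi tq}\,t^{s-1}\,dt .$$
Since $f(q)\to\infty$ as $q\to0$, the functions $F_\tau$ and $G_\tau$ are exhaustions, uniformly for $\tau$ in a compact subset of $(0,\infty)$.
They are smooth in $(\tau,\Lambda)$. They are real analytic in $\Lambda$, because the defining series converges locally uniformly
on the complex symmetric matrices with positive definite real part.

\begin{lem}\label{derivative}
If $0<\tau\leq1$ and $\Lambda$ is a critical point of $G_\tau$ of index at most $k$, then
$\partial_\tau G_\tau(\Lambda)\leq-1$.
\end{lem}
\begin{proof}
Write $q=|v|^2$, and let all sums be over $v\in\Lambda-\{0\}$. By (\ref{critical}), $n\sigma=-\sum qf'(q)$.
The space $\Sym_0$ has dimension $(n-1)(n+2)/2$, and the trace of $P$ on it is $(1-1/n)\sum q^2f''(q)$.
By (\ref{hessian}), all but at most $k$ eigenvalues of $P$ on $\Sym_0$ are at least $\sigma$. Therefore
\begin{equation}\label{trace}
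\sum q^2f''(q)\geq\Big(\frac n2+1-\kappa\Big)n\sigma .
\end{equation}
Integration by parts gives $-qf'(q)=sf(q)+\tau^se^{-\pi\tau q}$. Differentiating this in $q$ gives
$q^2f''(q)=-(s+1)qf'(q)+\pi q\,\tau^{s+1}e^{-\pi\tau q}$. Summing over $v$, we obtain
$$n\sigma=sF_\tau+\tau^s\theta_\tau,\qquad\sum q^2f''(q)=(s+1)n\sigma-\tau^{s+1}\partial_\tau\theta_\tau .$$
By Lemma \ref{gauss}(1), $-\tau\partial_\tau\theta_\tau\leq\frac n2(1+\theta_\tau)$. So (\ref{trace}) implies that
$$\frac n2\,\tau^s(1+\theta_\tau)\geq(u-\kappa)(sF_\tau+\tau^s\theta_\tau),$$
or equivalently
$$(s+\kappa)\,\tau^s\theta_\tau\geq(u-\kappa)sF_\tau-\frac n2\,\tau^s .$$
Since $s\geq u$, we have $(u-\kappa)s\geq b(s+\kappa)$. Also $n/2\leq2(s+\kappa)$. Hence
$$-\tau\partial_\tau F_\tau=\tau^s\theta_\tau\geq bF_\tau-2\tau^s,$$
and so $\partial_\tau G_\tau=\tau^{b-1}(bF_\tau+\tau\partial_\tau F_\tau)-3\leq2\tau^{b+s-1}-3\leq-1$.
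\end{proof}

Fix a family of dimension at most $k$ with base $B$, and consider the min-max value
$$\mu(\tau)=\inf_{\text{metrics}}\ \max_B\,G_\tau .$$
The next lemma combines two familiar ideas from the calculus of variations: the bound on the index of a min-max critical point
\cite{ls}, and the differentiation of a min-max value with respect to a parameter \cite{st}.

\begin{lem}\label{monotone}
The function $\mu$ is nonincreasing on $(0,1]$.
\end{lem}
\begin{proof}
For $\tau$ in a compact interval, all metrics with $\max_BG_\tau\leq\mu(\tau)+1$ take values in one thick part.
On this thick part, $\partial_\tau G_\tau$ is bounded. Hence $\mu$ is continuous.

For every $\tau$, the function $G_\tau$ has a critical point of index at most $k$ with value $\mu(\tau)$.
Otherwise, by compactness, it has no such critical point with value in $[\mu(\tau)-\varepsilon,\mu(\tau)+\varepsilon]$ for some $\varepsilon>0$.
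Propositions \ref{morse} and \ref{compress} would then give a metric with $\max_BG_\tau<\mu(\tau)-\varepsilon$, which is impossible.

Since $\mu$ is continuous, it suffices to show that for each $\tau<1$, we have $\mu(\tau+h)<\mu(\tau)$ for all small $h>0$.
Suppose instead that $\mu(\tau+h_j)\geq\mu(\tau)$ for a sequence $h_j\downarrow0$. Let $\Lambda_j$ be a critical point of $G_{\tau+h_j}$
of index at most $k$ and value $\mu(\tau+h_j)$. After changing the markings and passing to a subsequence, $\Lambda_j$ converges to some $\Lambda$.
This is a critical point of $G_\tau$ of index at most $k$ and value $\mu(\tau)$.

Since $\nabla G_{\tau+h_j}(\Lambda_j)=0$, we have $|\nabla G_\tau(\Lambda_j)|=O(h_j)$.
The {\L}ojasiewicz gradient inequality \cite{lo} for the real analytic function $G_\tau$ says that
$|G_\tau-G_\tau(\Lambda)|\leq C|\nabla G_\tau|^\beta$ near $\Lambda$, for some $C>0$ and $\beta>1$.
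So $G_\tau(\Lambda_j)=\mu(\tau)+o(h_j)$, and
$$\mu(\tau+h_j)=G_{\tau+h_j}(\Lambda_j)=\mu(\tau)+h_j\,\partial_\tau G_\tau(\Lambda)+o(h_j).$$
By Lemma \ref{derivative}, this is less than $\mu(\tau)$ for large $j$, a contradiction.
\end{proof}

The well-rounded retract provides the initial value.

\begin{lem}\label{initial}
Let $\tau_0=n^{-n/u}$. Then $F_{\tau_0}(\Lambda)\leq5\tau_0^{-u}$ for every $\Lambda\in W_n$.
\end{lem}
\begin{proof}
We have $1\leq m(\Lambda)\leq n$. A nonzero vector of $\Lambda^*$ has a nonzero integral inner product with some minimal vector of $\Lambda$,
so $m(\Lambda^*)\geq1/n$. Parts (1) and (3) of Lemma \ref{gauss} now give
$$\theta_t(\Lambda)\leq
\begin{cases}
2t^{-n/2}&\text{if }t\leq n^{-2},\\
2(n/t)^{n/2}&\text{if }t\leq n,\\
e^{-t}&\text{if }t\geq n.
\end{cases}$$
Note that $\tau_0\leq n^{-4}$ and $\tau_0^{-u}=n^n$. Integrating over $[\tau_0,n^{-2}]$, $[n^{-2},n]$ and $[n,\infty)$, and using
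$1\leq u\leq n/4$, we obtain
$$F_{\tau_0}(\Lambda)\leq2\tau_0^{-u}+2n^{n/2+2u}+(s-1)!\leq5n^n.\qedhere$$
\end{proof}

\begin{prop}\label{param}
Every family of dimension at most $k$ has a metric for which all fibers satisfy
$$\pi\,m\geq\frac se\,\big(5n^{1+4k/u}\big)^{-1/s}.$$
\end{prop}
\begin{proof}
By Example \ref{wr}, the family has a metric with values in $W_n$. Since $\kappa n\leq2k$, Lemmas \ref{monotone} and \ref{initial} give
$$\mu(1)\leq\mu(\tau_0)\leq5\tau_0^{b-u}=5n^{2\kappa n/u}\leq5n^{4k/u}.$$
Hence there is a metric with $F_1=G_1+3\leq9n^{4k/u}$ at every point of $B$. Keeping only the term of one minimal vector,
$$F_1\geq\int_1^\infty e^{-\pi tm}\,t^{s-1}\,dt\geq\frac{s!\,(\pi m)^{-s}-1}s .$$
Therefore $s!\,(\pi m)^{-s}\leq9s\,n^{4k/u}+1\leq5n^{1+4k/u}$. The result follows from $s!\geq(s/e)^s$.
\end{proof}

The second result of this paper is obtained by optimizing $u$.

\begin{thm}\label{mh}
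Let $n\geq20$ and $0\leq k\leq n^2/(100\log n)$. Every family of dimension at most $k$ has a metric for which all fibers have
packing density
$$\Delta\geq\frac{2^{-n}}{200\,n^3}\,e^{-8\sqrt{k\log n}} .$$
In particular, $w_k(n)\geq(1+o(1))\,n/2\pi e$ when $k=o(n^2/\log n)$.
\end{thm}
\begin{proof}
Take $u=1+2\sqrt{k\log n}$. Then $u\leq1+n/5\leq n/4$ and $k\leq n(n-1)/8$, so Proposition \ref{param} applies.
We have $n/2s\leq2$, and $(n/2)!\leq n\,(n/2e)^{n/2}$ by Stirling's formula. Hence
$$2^n\Delta\geq\frac{(1-2u/n)^{n/2}}{25\,n^{3+8k/u}}\geq\frac1{25n^3}\exp\Big(-2u-\frac{8k\log n}u\Big)
\geq\frac{e^{-8\sqrt{k\log n}}}{25e^2n^3},$$
and $25e^2<200$. The last statement follows by taking $(n/2)$-th roots.
\end{proof}

\begin{rem}\label{threshold}
The order $n^2/\log n$ cannot be improved. For $k\leq\binom n2$, the minimality of $d$ gives $k\leq(n-d+1)n$. So by Theorem \ref{main},
$$w_k(n)\leq n^{d/n}\leq2\,n^{1-k/n^2}.$$
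On the other hand, Proposition \ref{param} with $u=n/4$ gives $w_k(n)\geq c'\,n^{1-64k/n^2}$ for $n\geq 4$ and $k\leq n(n-1)/8$, where $c'>0$ is absolute.
Therefore, as $n\to\infty$, the width $w_k(n)$ is comparable with the Hermite constant $\gamma_n$ if and only if $k=O(n^2/\log n)$.
\end{rem}

It is natural to ask whether the logarithm in (\ref{law}) can be removed for all $k$, so that $w_k(n)$ is comparable with
$\gamma_d^{\,d/n}$. The results above prove this only when $k$ is within $O(n^2/\log n)$ of $0$, or within
$O(n^2/\log^2n)$ of $\binom n2$.

\begin{rem}\label{teich}
We end with the comparison to the Teichm\"uller space, which was the starting point of \cite{ji}.
By Theorem \ref{main}, the widths of $X_n$ tend to infinity as long as $k$ is at most a fixed fraction, less than one, of the virtual cohomological dimension.
The corresponding statement for the systole on $\T_g$ fails already at $k=2g-4$, about half of the virtual cohomological dimension $4g-5$.

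To see this, let $g\geq3$, and let $\iota$ be the involution of a hyperelliptic surface $\Sigma$. Teichm\"uller's theorem identifies $\T_g$
equivariantly with a ball in the space of holomorphic quadratic differentials on $\Sigma$. The $(-1)$-eigenspace of $\iota$ in this space has real
dimension $2g-4$. A family of hyperbolic surfaces over $\R P^{2g-4}$ with monodromy $\iota$ gives a map
$\varphi:S^{2g-4}\to\T_g$ such that $\varphi(-x)=\iota\varphi(x)$. By the Borsuk--Ulam theorem, the component of $\varphi$ in the
$(-1)$-eigenspace vanishes somewhere. So every such family contains a hyperelliptic surface, and the systole of a hyperelliptic surface is bounded
independently of $g$ \cite{bav}.
\end{rem}

\end{document}
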